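\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\let\div\relax
\DeclareMathOperator\div{div}
\DeclareMathOperator\Id{Id}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\sgn{sgn}
\newcommand\T{\mathbb T}
\newcommand\D{\mathcal D}

\title[The sharp rate of instantaneous blowup]{The sharp rate of instantaneous blowup for MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how slowly a solution of the incompressible magnetohydrodynamic (MHD) system on $\T^d$ can blow up instantaneously. Let $f(t)\le t^{-1/2}$ satisfy a mild regularity condition, and let $d\ge3$. A classical solution branches at a given time $T_*$ into a weak solution that is smooth for $t>T_*$ and obeys
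$\|u(t)\|_{L^\infty}\asymp\|B(t)\|_{L^\infty}\asymp f(t-T_*)$
at all times shortly after $T_*$ if and only if $\int_0^1f^2=\infty$. The solutions are bounded in $W^{-1,\infty}$, and for suitable $f$ they are continuous in $B^{-1}_{\infty,q}$ for every $q>2$. The same criterion holds for the velocity when $d=2$, and for the Navier--Stokes equations in all dimensions $d\geq2$. A planar magnetic field, on the other hand, stays bounded whenever the velocity obeys a Type~I bound.
\end{abstract}

\maketitle

\begingroup
\setlength{\parskip}{0pt}
\tableofcontents
\endgroup

\section{Introduction}

This paper concerns the viscous and resistive MHD equations
\begin{equation}\label{mhd}
\begin{split}
\partial_tu-\Delta u+u\cdot\nabla u-B\cdot\nabla B+\nabla p&=0,\\
\partial_tB-\Delta B+u\cdot\nabla B-B\cdot\nabla u&=0,\\
\div u=\div B&=0
\end{split}
\end{equation}
on $\T^d\times[0,T]$, $d\ge2$. The velocity $u$ and the magnetic field $B$ take values in $\mathbb R^d$. For $B=0$ these are the Navier--Stokes equations.

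\begin{definition}
A weak solution of \eqref{mhd} with divergence-free data $u_0,B_0\in L^2$ is a pair of divergence-free fields $u,B\in L^2(\T^d\times[0,T])$ such that
\begin{align*}
\int u_0\cdot\varphi(0)+\int_0^T\!\!\int u\cdot(\partial_t\varphi+\Delta\varphi+u\cdot\nabla\varphi)-B\cdot(B\cdot\nabla\varphi)&=0,\\
\int B_0\cdot\varphi(0)+\int_0^T\!\!\int B\cdot(\partial_t\varphi+\Delta\varphi+u\cdot\nabla\varphi)-u\cdot(B\cdot\nabla\varphi)&=0
\end{align*}
for all smooth divergence-free $\varphi$ vanishing for $t\geq T$. It is classical on a time interval if it is smooth in $(x,t)$ there.
\end{definition}

The system is invariant under $(u,B)\mapsto\lambda(u,B)(\lambda x,\lambda^2t)$. This scaling singles out the Type~I rate $t^{-1/2}$ for the $L^\infty$ norm. It also preserves the endpoint Ladyzhenskaya--Prodi--Serrin space $L^2_tL^\infty_x$ and the spaces
\[
\dot W^{-1,\infty}\subset BMO^{-1}\subset\dot B^{-1}_{\infty,\infty}.
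\]

A weak solution \emph{blows up instantaneously} at $T_*$ if it is classical on $[0,T_*]$ and on $(T_*,T]$ but is unbounded as $t\to T_*+$. Cheskidov, Dai and Palasek \cite{CDP} discovered this phenomenon for the Navier--Stokes equations, and Dai \cite[Theorem 1.2]{Dai} extended it to \eqref{mhd}. Their solutions obey the Type~I bound, and they attain it along a sequence of times. We ask which other rates occur, and whether a rate can be attained at every time.

\subsection{Main results}

\begin{definition}\label{def:rate}
A \emph{rate} is a function $f(t)=\omega(t)/\sqrt t$, where $\omega:(0,\infty)\to(0,1]$ is continuous and, for some $C_\omega\geq1$ and $\delta\in(0,\frac12)$,
\begin{equation}\label{regular}
\omega(s)\le C_\omega\,\omega(t)\max\{t/s,\,s/t\}^{\delta}\qquad\text{for all }s,t>0 .
\end{equation}
We call $\omega$ slowly varying if $\omega(\lambda t)/\omega(t)\to1$ as $t\to0$, locally uniformly in $\lambda>0$.
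\end{definition}

\begin{theorem}\label{thm:main}
Let $d\ge3$, let $(U,H)$ be a classical solution of \eqref{mhd} on $[0,T]$, let $T_*\in[0,T)$, and let $f$ be a rate. Write $\tau=t-T_*$.

\textup{(a)} Suppose that
\begin{equation}\label{diverge}
\int_0^1f(t)^2\,dt=\infty .
\end{equation}
There is $\kappa_0>0$, depending only on $d$, $\delta$, $T$ and $\sup|(U,H)|$, and there are pairwise distinct weak solutions $(u,B)$ on $\T^d\times[0,T]$, one for each $\kappa\in(0,\kappa_0]$, with the following properties.
\begin{enumerate}[1.,ref=\arabic*,left=1em]
\item $(u,B)=(U,H)$ on $[0,T_*]$, and $(u,B)$ is classical on $(T_*,T]$.
\item For all sufficiently small $\tau>0$,
\begin{gather*}
\|u(t)\|_\infty\asymp\|B(t)\|_\infty\asymp\kappa f(\tau),\\
\|\nabla\times u(t)\|_\infty\asymp\|\nabla u(t)\|_\infty\asymp\|\nabla\times B(t)\|_\infty\asymp\|\nabla B(t)\|_\infty\asymp\frac{\kappa f(\tau)}{\sqrt\tau}.
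\end{gather*}
If $\omega$ is slowly varying, then $\|u(t)\|_\infty/f(\tau)$ and $\|B(t)\|_\infty/f(\tau)$ tend to $\kappa$.
\item $u,B\in L^\infty_tW^{-1,\infty}_x$, and both are weak-* continuous in $BMO^{-1}$. For $t\in(T_*,T]$ and $s\in(0,1]$,
\[
\|(u-U,B-H)(t)\|_\infty\le C\kappa f(\tau),\qquad\|e^{s\Delta}(u-U,B-H)(t)\|_\infty\le C\kappa f(s).
\]
\item $u,B\in L^2([0,T];L^p)$ for every $p<\infty$.
\end{enumerate}

\textup{(b)} If \eqref{diverge} fails, then $(U,H)$ is the only weak solution that equals $(U,H)$ on $[0,T_*]$ and satisfies $\|(u,B)(t)\|_\infty\lesssim f(\tau)$ on $(T_*,T]$.
\end{theorem}

The restriction $d\geq3$ concerns only the magnetic field, and for that field it is necessary.

\begin{theorem}\label{thm:2d}
\textup{(a)} Theorem \ref{thm:main} holds for every $d\ge2$ if item 2 is asserted only for $u$. In this version one can take $B\equiv0$ when $H\equiv0$, so the result holds for the Navier--Stokes equations.

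\textup{(b)} Let $d=2$. Let $(u,B)$ be a weak solution with smooth data that is classical on $(0,T]$ and satisfies $\|u(t)\|_\infty\le C_0t^{-1/2}$ for some $C_0$. Then $B\in L^\infty(\T^2\times[0,T])$. If $B_0=0$, then $B\equiv0$.
\end{theorem}

After the blowup, the solution can be made to follow an arbitrary classical solution with the right mean.

\begin{theorem}\label{thm:target}
Let $d\ge3$ and let $f$ be a rate satisfying \eqref{diverge}. Let $u_0,B_0$ be smooth and divergence-free, and let $(U,H)$ be any classical solution on $[0,T]$ with the same spatial means as $(u_0,B_0)$. For every small $\kappa>0$ there is a weak solution with data $(u_0,B_0)$, classical on $(0,T]$ and bounded in $W^{-1,\infty}$, such that items 2 and 4 hold with $T_*=0$ and
\[
\|(u-U,B-H)(t)\|_\infty\le C\kappa f(t),\qquad0<t\le T.
\]
Here $C$ is independent of $\kappa$. The same is true for the Navier--Stokes equations when $d\ge2$.
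\end{theorem}

\begin{corollary}\label{cor}
For $f(t)=(t\log(e+1/t))^{-1/2}$, the solutions of Theorems \ref{thm:main}\textup{(a)} and \ref{thm:2d}\textup{(a)} belong to
\[
C([0,T];B^{-1}_{\infty,q})\cap L^{2,q}([0,T];L^\infty)\qquad\text{for all }2<q\le\infty .
\]
Their distance to $(U,H)$ in each of these spaces is $O(\kappa)$.
\end{corollary}

Let us compare these statements with earlier work. For $\omega\equiv1$, Theorem \ref{thm:main} gives $\sqrt\tau\|u(t)\|_\infty\to\kappa$ and $\sqrt\tau\|B(t)\|_\infty\to\kappa$, in place of the lower bounds along a sequence in \cite{CDP,Dai}. For $\omega(t)\to0$ it gives blowup strictly slower than Type~I. If such an $\omega$ is slowly varying, applying the theorem to $\min\{\omega/\kappa,1\}$ even gives $\|u(t)\|_\infty/f(\tau)\to1$. The bound in $W^{-1,\infty}$ was obtained in \cite{CDP,Dai} for $d\ge3$ only.

The weakened Ladyzhenskaya--Prodi--Serrin and Beale--Kato--Majda bounds of \cite{CDP,Dai} correspond to a particular choice of $f$. Given a nondecreasing unbounded $\Lambda\geq1$, take $\omega(t)=\sup_m\min\{t/t_m,t_m/t\}^{1/4}$, where $t_m\to0$ so fast that $\int_0^1\omega(t)\,dt/(t\Lambda(t^{-1/8}))<\infty$. By item 2, the Type~I rate is attained at the times $T_*+t_m$, and both $\|u\|_\infty^2/\Lambda(\|u\|_\infty)$ and $\|\nabla u\|_\infty/\Lambda(\|\nabla u\|_\infty)$ are integrable in time.

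Non-uniqueness from rough critical data, with solutions smooth for $t>0$, was found by Coiculescu and Palasek \cite{CP}. See \cite{CLY5,MNY} for related results on MHD, and \cite{ChL} for an inverse cascade in the advection-diffusion equation. The result closest to Corollary \ref{cor} is due to Chen, Liu and Yin \cite{CLY}. For Navier--Stokes solutions that are continuous in $\dot B^{-1}_{\infty,q}$ and smooth for $t>0$, they prove uniqueness when $q\le2$. When $q>2$ they construct data, arbitrarily close to a given smooth datum, that admit two such solutions. Corollary \ref{cor} shows that uniqueness fails at \emph{every} smooth datum, including zero.

For planar MHD, Dai and Yang \cite[Theorem 1.5]{DY} constructed Type~I blowup of the velocity with $\|B(t)\|_\infty\lesssim\tau^{-1/2}$, and suggested that the planar geometry tends to prevent magnetic blowup. Theorem \ref{thm:2d}(b) confirms this for all Type~I velocities. In particular, the magnetic lower bound of \cite{Dai} for $d=2$ can hold only for fields with a third component, which the building blocks of that paper do have. Remark \ref{rem:2.5} covers that setting.

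Condition \eqref{regular} cannot be replaced by monotonicity of $f$; see Proposition \ref{prop:monotone}. We do not prescribe rates faster than Type~I, nor a large constant at the Type~I rate. As in \cite{CDP,Dai}, the solutions are not Leray--Hopf solutions.

\textbf{Organization of the paper.} Section \ref{sec:notation} fixes the notation and Section \ref{sec:ideas} describes the method. Section \ref{sec:blocks} provides the building blocks. They are assembled into an approximate solution in Section \ref{sec:principal}, which is corrected in Section \ref{sec:perturbation}. The theorems are proved in Section \ref{sec:proof}, and one technical lemma is proved in the appendix.

\section{Notations}\label{sec:notation}

We write $\T^d=(\mathbb R/2\pi\mathbb Z)^d$, $\langle g\rangle$ for the mean of $g$, $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|_{C^\beta}$ for the full H\"older norm, and $\mathbb P$ for the Leray projection. The Euclidean heat kernel is $\Theta_t$. Our conventions are $(a\otimes b)_{ik}=a_ib_k$, $(\nabla a)_{ik}=\partial_ka_i$ and $(\div A)_i=\sum_k\partial_kA_{ik}$. For $\eta\in\mathbb Z^d\setminus\{0\}$ and an integer $N\ge1$, an \emph{$(\eta,N)$-wave} is a function $\gamma_0(N\eta\cdot x)$ with $\gamma_0\in C^\infty(\T)$ of mean zero.

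We work with the Els\"asser pair $z=(z^+,z^-)=(u+B,u-B)$ and set
\[
\D A=(\mathbb P\div A,\ \mathbb P\div A^T),\qquad\{z,w\}=z^+\otimes w^-+w^+\otimes z^- .
\]
The operator $\D$ annihilates $g\Id$ for every scalar function $g$, and the two components of $\D A$ agree if $A$ is symmetric. System \eqref{mhd} becomes $\partial_tz-\Delta z+\D(z^+\otimes z^-)=0$. Testing against Fourier modes shows that $z\in L^2_{t,x}$ is a weak solution with datum $z_0$ exactly when
\begin{equation}\label{mild}
z(t)=e^{t\Delta}z_0-\int_0^te^{(t-s)\Delta}\D(z^+\otimes z^-)(s)\,ds
\end{equation}
in distributions. We always use this representative, which is continuous in time with values in distributions.

Two standard facts will be used. The first is
\begin{equation}\label{oseen}
\|e^{t\Delta}\D A\|_\infty\le Ct^{-1/2}\|A\|_\infty .
\end{equation}
The second is that a solution of \eqref{mild} that is locally bounded on $(0,T]$ is classical there, and
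\begin{equation}\label{smoothing}
\|\nabla^mz(t)\|_\infty\le C_m\,t^{-m/2}\sup_{[t/2,t]}\|z\|_\infty ,
\end{equation}
where $C_m$ depends only on $d$, $m$ and an upper bound for $\sqrt t\sup_{[t/2,t]}\|z\|_\infty$. See \cite[Section 4]{KNSS}. The argument there uses only the kernel bounds and the bilinearity of the nonlinear term.

Given a rate $f$, fix $\beta=\frac12(\frac12-\delta)$. By \eqref{regular}, $t^{-\beta}\lesssim f(t)$ on bounded intervals and $t^{-\beta}=o(f(t))$ as $t\to0$. We use the norms
\begin{gather*}
\|z\|_*=\sup_{0<s\le1}s^\beta\|e^{s\Delta}z\|_\infty,\qquad
\|z\|_f=\sup_{0<s\le1}\frac{\|e^{s\Delta}z\|_\infty}{f(s)},\\
\|z\|_{-1}=\inf\{\|a\|_\infty+\|A\|_\infty:\ z=a+\div A\}.
\end{gather*}
The last is the norm of $W^{-1,\infty}$. The identity $z=e^\Delta z-\div\int_0^1\nabla e^{s\Delta}z\,ds$ and the inequality $\beta<\frac12$ give
\begin{equation}\label{embed}
\|z\|_f+\|z\|_{-1}\lesssim\|z\|_*\le\|z\|_\infty .
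\end{equation}

\textbf{Setting of Sections \ref{sec:ideas}--\ref{sec:perturbation}.} The blowup time is $0$, the rate $f$ satisfies \eqref{diverge}, and $0<\kappa\le1$. We are given a smooth divergence-free pair $z_0$ and a classical solution $V=(V^+,V^-)$ on $[0,T]$ such that $y=V(0)-z_0$ has mean zero. Two cases are treated together:
\begin{itemize}[left=1em]
\item the \emph{magnetic case}: $d\ge3$, and $\mathcal M$ is the space of all $d\times d$ matrices;
\item the \emph{hydrodynamic case}: $d\ge2$, $y^+=y^-$, and $\mathcal M$ is the space of symmetric matrices.
\end{itemize}
In both cases $A_0=\Delta^{-1}(\nabla y^++(\nabla y^-)^T)$ is smooth, takes values in $\mathcal M$, and satisfies $\D A_0=y$. Constants $C$ may depend on $d,f,T,V,z_0$, but not on $\kappa$ or on the step of the iteration.

\section{Main ideas of the construction}\label{sec:ideas}

We use the inverse cascade of \cite{CDP}, which builds on \cite{CP}. Each generation of oscillations is created by the stress of a much faster generation, and the supports shrink from one generation to the next. Spreading a stress over many frequencies of small amplitude goes back to Bourgain and Pavlovi\'c \cite{BP}. It is used for non-uniqueness in \cite{CLY}, together with a contraction in a time-weighted $L^\infty$ space like the one in Section \ref{sec:perturbation}.

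We add two ingredients. The first is a family of profiles built from the complex Riesz products of Salem and Zygmund \cite{SZ}. They fit under any rate satisfying \eqref{diverge} while their potentials remain bounded. An analogous square-integrability threshold governs inner functions in weighted Bloch spaces \cite{AAN}. The second is a thin shear layer, which produces the lower bounds at all times.

\subsection{Geometric lemma}

In Els\"asser variables the symmetric and skew-symmetric stresses form a single matrix. The following elementary statement then takes the place of the coupled lemma of \cite{Dai}.

\begin{lemma}\label{lem:geometric}
There are triples $(\xi_j^+,\xi_j^-,\eta_j)$ of nonzero integer vectors, $1\le j\le J$, with $\xi_j^\pm\cdot\eta_j=0$, such that the matrices $\xi_j^+\otimes\xi_j^-$ span $\mathcal M$ and add up to $(2d-1)\Id$. In the hydrodynamic case $\xi_j^+=\xi_j^-$.
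\end{lemma}

\begin{proof}
For each $i$ take $(e_i,e_i,e_k)$ with some $k\ne i$. For each $i<k$ take the two triples $(e_i\pm e_k,e_i\pm e_k,e_i\mp e_k)$. The resulting matrices span the symmetric ones and add up to $(2d-1)\Id$. In the magnetic case add, for each $i\ne k$, the two triples $(e_i,\pm e_k,e_l)$ with some $l\notin\{i,k\}$. Their contributions to the sum cancel.
\end{proof}

We write $\nu_j=\eta_j/|\eta_j|$.

\subsection{Heuristics of the construction}

Let $g$ be a solution of the heat equation that depends on $x$ only through $\eta_j\cdot x$ and has mean zero. Consider the shear $b(x)\,\partial_{\nu_j}g\,(\xi_j^+,\xi_j^-)$ with a slowly varying amplitude $b$. Since
\begin{equation}\label{square}
(\partial_t-\Delta)\tfrac12g^2=-(\partial_{\nu_j}g)^2,
\end{equation}
the averaged stress that it exerts during its life is $\frac12\langle g(0)^2\rangle\,b^2\,\xi_j^+\otimes\xi_j^-$. If $\|\nabla g(t)\|_\infty\lesssim f(t)$, the part of $g(0)$ at frequency $4^k$ has size at most about $\omega(16^{-k})$. A stress of order one is therefore available at arbitrarily high frequencies precisely when $\sum_k\omega(16^{-k})^2=\infty$, which is \eqref{diverge}.

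By Lemma \ref{lem:geometric}, a term $\D R$ in the initial datum can thus be traded for such shears. Their own initial value has the form $\D R'$, where $R'$ is bounded and has smaller support, and it can be traded in turn. After infinitely many steps nothing is left at time $0$.

We apply this to the initial value of $V+\kappa I$, where $I$ is an exact shear solution of size $f(t)$ concentrated near a hyperplane. The cascade takes place off that hyperplane and has size $o(f(t))$. It changes the initial datum to $z_0$, while the blowup rate is that of $\kappa I$.

\section{Building blocks}\label{sec:blocks}

\subsection{Frequency scales}

Put $\omega_k=\omega(16^{-k})$ for $k\geq0$. By \eqref{regular} and \eqref{diverge}, $\sum_k\omega_k^2=\infty$. With $x_k=4^k\sqrt t$, condition \eqref{regular} gives $\omega_k\le C_\omega\omega(t)\max\{x_k,x_k^{-1}\}^{2\delta}$. Since $2\delta<1$,
\begin{equation}\label{dyadic}
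\sum_{k\ge0}\omega_k\min\{4^k,4^{-k}t^{-1}\}=t^{-1/2}\sum_{k\ge0}\omega_k\min\{x_k,x_k^{-1}\}\le Cf(t),\qquad t>0 .
\end{equation}

\subsection{The potential profiles}

\begin{lemma}\label{lem:profiles}
For every $\theta\in(0,1)$ there are an integer $N$ with $N^{-\beta}\le\theta$, real $(\eta_j,N)$-waves $G_j$ for $1\le j\le J$, and a function $h:[0,\infty)\to[0,1]$ with $h(0)=1$, such that $g_j(t)=e^{t\Delta}G_j$ and $F_j=\partial_{\nu_j}g_j$ satisfy
\begin{gather}
\|G_j\|_\infty+\int_0^\infty\|F_j(t)\|_\infty^2\,dt\le C,\label{P1}\\
\|F_j(t)\|_\infty\le\theta f(t),\label{P2}\\
\|F_j(t)\|_\infty\|F_{j'}(t)\|_\infty\le\theta t^{-1/2-\beta}\qquad(j\ne j'),\label{P3}\\
\big|\tfrac12\langle g_j(t)^2\rangle-h(t)\big|\le\theta\qquad(t\geq0).\label{P4}
\end{gather}
The constant $C$ does not depend on $\theta$.
\end{lemma}

\begin{proof}
Let $L$ be a large integer. We choose finite blocks $\mathcal N_{l,j}$ of consecutive integers, for $1\le l\le L$ and $1\le j\le J$, one after another in the lexicographic order of $(l,j)$. With each block we choose coefficients such that
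\[
0\le\epsilon_k\le\frac{\omega_k}L,\qquad\frac12\sum_{k\in\mathcal N_{l,j}}\epsilon_k^2=\frac1L .
\]
This is possible wherever the block begins, because $\sum\omega_k^2=\infty$. The first block begins at an index $k_0$ for which $N=4^{k_0}$ satisfies $N^{-\beta}\le\theta$. Consecutive blocks are separated by at least $L$. One more condition on the starting points is imposed below.

Let $\mathcal N_j=\bigcup_l\mathcal N_{l,j}$ and $c_0=(2/\sinh1)^{1/2}$. Define the finite products
\[
\Pi_{j,k}=\prod_{m\in\mathcal N_j,\ m\le k}\big(1+i\epsilon_m\cos(4^m\eta_j\cdot x)\big),\qquad G_j=c_0\operatorname{Im}\Pi_{j,\infty}.
\]
Then $|\Pi_{j,k}|^2\le\exp\sum_{m\in\mathcal N_j}\epsilon_m^2=e^2$, which bounds $G_j$. Telescoping gives
\[
G_j=\sum_{k\in\mathcal N_j}D_k,\qquad D_k=c_0\epsilon_k\cos(4^k\eta_j\cdot x)\operatorname{Re}\Pi_{j,k-1}.
\]
The frequencies of $D_k$ have the form $n\eta_j$ with $N\mid n$ and $\frac234^k\le|n|\le\frac434^k$. Hence $G_j$ is an $(\eta_j,N)$-wave, the terms $D_k$ have disjoint spectra, and
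\begin{equation}\label{Dk}
\|\nabla e^{t\Delta}D_k\|_\infty\le C\epsilon_k4^ke^{-c16^kt}.
\end{equation}
By \eqref{dyadic}, $\|F_j(t)\|_\infty\le Cf(t)/L$, which gives \eqref{P2} for large $L$. Squaring the sum of \eqref{Dk} and integrating, we find
$\int_0^\infty\|F_j\|_\infty^2\le C\sum_{k,m\in\mathcal N_j}\epsilon_k\epsilon_m4^{-|k-m|}\le C$. This proves \eqref{P1}.

Let $\Phi_{l,j}(t)$ be the sum of the right-hand sides of \eqref{Dk} over $\mathcal N_{l,j}$. It is a bounded function of $t$. If the block begins at $k_1$, then also $\Phi_{l,j}(t)\le C4^{-2\beta k_1}t^{-1/2-\beta}$. We begin each block so late that the product of $\Phi_{l,j}$ with the sum of all the earlier functions $\Phi$ is at most $\theta(LJ)^{-1}t^{-1/2-\beta}$. Different directions use different blocks, so \eqref{P3} follows.

It remains to prove \eqref{P4}. No nontrivial sum $\sum c_m4^m$ with $c_m\in\{0,\pm1,\pm2\}$ vanishes. Thus, if $\Pi$ is the product over the first $l$ blocks of $\mathcal N_j$,
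\[
\langle|\Pi|^2\rangle=\prod(1+\tfrac12\epsilon_m^2),\qquad\langle\Pi^2\rangle=\prod(1-\tfrac12\epsilon_m^2).
\]
These products equal $e^{\pm l/L}+O(1/L)$, and $2(\operatorname{Im}\Pi)^2=|\Pi|^2-\operatorname{Re}\Pi^2$. By orthogonality,
\begin{equation}\label{partial}
\frac12\sum_{l'\le l}\ \sum_{k\in\mathcal N_{l',j}}\langle D_k^2\rangle=\frac{\sinh(l/L)}{\sinh1}+O(1/L).
\end{equation}
Let $l(t)$ be the number of indices $l$ such that $16^kt\le1$ for all $k\in\bigcup_j\mathcal N_{l,j}$. Since the blocks are separated, $16^kt\le16^{-L}$ on the blocks with $l<l(t)$, and $16^kt\ge16^L$ on those with $l>l(t)+1$. The symbol of $e^{t\Delta}$ is $1+O(1/L)$ on the spectra of the former and $O(1/L)$ on those of the latter. By \eqref{partial}, the two remaining values of $l$ contribute $O(1/L)$. Hence \eqref{P4} holds for large $L$ with $h(t)=\sinh(l(t)/L)/\sinh1$.
\end{proof}

\subsection{The shear layer}

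Fix an even $\chi_0\in C_c^\infty(-2,2)$ that equals $1$ on $[-1,1]$ and is nonincreasing on $[0,\infty)$. Let $\psi(s)=\sqrt\pi\sgn(s)(\chi_0(s)-\chi_0(4s))$. Define a $2\pi$-periodic function $G_0$ and a solution $F_0$ of the heat equation by
\[
G_0(s)=\sum_{k\ge0}\omega_k\psi(4^ks)\quad(|s|\le\pi),\qquad F_0(t)=\partial_se^{t\partial_s^2}G_0 .
\]
The function $G_0$ is odd, smooth away from $0$, nonnegative on $[0,\pi]$, and bounded by $\sqrt\pi$. In particular $\|F_0(t)\|_\infty\le Ct^{-1/2}$ with an absolute constant, and $F_0$ is bounded uniformly in $t$ on every compact subset of $\T\setminus\{0\}$.

Placing the derivative either on $\psi$ or on the heat kernel gives, for any bounded sequence $(c_k)$,
\begin{equation}\label{layer-sum}
\Big\|\partial_se^{t\partial_s^2}\sum_kc_k\psi(4^k\cdot)\Big\|_\infty\le C\sum_k|c_k|\min\{4^k,4^{-k}t^{-1}\}.
\end{equation}

\begin{lemma}\label{lem:layer}
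We have $\|F_0(t)\|_\infty\le Cf(t)$ for all $t>0$, and $F_0\in L^2([0,T];L^p)$ for $p<\infty$. For small $t$,
\[
\|F_0(t)\|_\infty\asymp f(t),\qquad\|\partial_sF_0(t)\|_\infty\asymp f(t)/\sqrt t .
\]
If $\omega$ is slowly varying, then $\|F_0(t)\|_\infty/f(t)\to1$ as $t\to0$.
\end{lemma}

\begin{proof}
The upper bounds follow from \eqref{layer-sum}, \eqref{dyadic} and heat smoothing. For $1<p<\infty$ and $t\le1$,
\[
\|F_0(t)\|_p\le C\sum_k4^{-k/p}\min\{4^k,t^{-1/2}\}\le C_pt^{-\frac12+\frac1{2p}},
\]
which is square integrable.

Next, $F_0(t,0)=\int_{\mathbb R}\frac s{2t}\Theta_t(s)G_0(s)\,ds$. The integrand is nonnegative for $|s|\le\pi$, and the rest contributes $O(1)$. Choose $k$ with $4^{-k}\le\sqrt t<4^{1-k}$. On $[4^{-k}/2,4^{-k}]$ we have $G_0\ge\omega_k\gtrsim\omega(t)$, so $F_0(t,0)\gtrsim f(t)$ for small $t$. For $\lambda>1$,
\[
\|F_0(t)\|_\infty\le\|F_0(\lambda t)\|_\infty+C\sqrt{\lambda t}\,\|\partial_sF_0(t)\|_\infty .
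\]
The first term is at most $C\lambda^{\delta-1/2}f(t)$. A large fixed $\lambda$ therefore gives the lower bound for $\partial_sF_0$.

Let $F_0^1$ be the function $F_0$ for $\omega\equiv1$. Its potential is $\sqrt\pi\sgn(s)\chi_0(s)$, so $\|F^1_0(t)\|_\infty=t^{-1/2}+O(1)$. By \eqref{layer-sum},
\[
\frac{\|F_0(t)-\omega(t)F_0^1(t)\|_\infty}{f(t)}\le C\sum_k\Big|\frac{\omega_k}{\omega(t)}-1\Big|\min\{x_k,x_k^{-1}\}.
\]
The terms with $x_k\notin[\lambda^{-1},\lambda]$ add up to $O(\lambda^{2\delta-1})$. If $\omega$ is slowly varying, the sum of the others tends to $0$ with $t$. This proves the last claim.
\end{proof}

Let $\mathbf m=2e_2\otimes e_1$ in the magnetic case and $\mathbf m=e_2\otimes e_1+e_1\otimes e_2$ in the hydrodynamic case. The shear layer is
\[
I(t)=e^{t\Delta}\D\big(G_0(x_1)\mathbf m\big).
\]
In the magnetic case its velocity and its magnetic field both equal $F_0(t,x_1)e_2$. In the hydrodynamic case its velocity is the same and its magnetic field is zero. In both cases $\D(I^+\otimes I^-)=0$.

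\section{The principal part of the solution}\label{sec:principal}

\subsection{One step of the cascade}

\begin{proposition}\label{prop:step}
Let $R\in C^\infty(\T^d;\mathcal M)$, let $\Omega\supset\supp R$ be open, and let $\varepsilon\in(0,1)$. Put $\lambda=(1+\|R\|_\infty)^{1/2}$. There are $R'\in C^\infty(\T^d;\mathcal M)$, a divergence-free pair $Z=W+Y$ and a matrix field $E$, with $W,Y,E$ smooth on $\T^d\times[0,T]$, such that
\begin{equation}\label{step-eq}
\partial_tZ-\Delta Z+\D(Z^+\otimes Z^-)=\D E,\qquad\|Z(0)-\D(R'-R)\|_*\le\varepsilon .
\end{equation}
The fields $R'$ and $W(t)$ are supported in $\Omega$, and for $0<t\le T$,
\begin{gather}
|\supp R'|\le\tfrac14|\Omega|,\qquad\|R'\|_\infty+\|W\|_{L^2_tL^\infty_x}\le C\lambda,\label{S1}\\
\|W(t)\|_\infty\le\varepsilon f(t),\quad\|Y(t)\|_\infty\le\varepsilon t^{-\beta},\quad\|W(t)\|_\infty+\|E(t)\|_\infty\le\varepsilon t^{-1/2-\beta},\label{S2}\\
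\|\D R'\|_f\le\varepsilon,\qquad\|Z(t)\|_f\le\|\D R\|_f+\varepsilon,\label{S3}\\
\|\D R'\|_{-1}\le C\lambda,\qquad\|Z(t)\|_{-1}\le\|\D R\|_{-1}+C\lambda .\label{S4}
\end{gather}
The constant $C$ is independent of $R$, $\Omega$ and $\varepsilon$. In the hydrodynamic case $Z^+=Z^-$ and $E$ is symmetric.
\end{proposition}

\begin{proof}
It suffices to obtain the estimates with $C\varepsilon$ in place of $\varepsilon$.

\textbf{Step I. Amplitudes.} By Lemma \ref{lem:geometric}, $R=\sum_j\ell_j(R)\,\xi_j^+\otimes\xi_j^-$ for fixed linear forms with $|\ell_j(R)|\le C_1|R|$. Take $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on $\supp R$. The smooth functions $a_j=\chi\,(C_1\lambda^2-\ell_j(R))^{1/2}$ satisfy
\[
\sum_ja_j^2\,\xi_j^+\otimes\xi_j^-=(2d-1)C_1\lambda^2\chi^2\Id-R .
\]
Fix $\varphi\in C^\infty(\T)$ with $\langle\varphi^2\rangle=1$, supported in an arc of length $2\pi/(8J)$. For a large integer $M$ put
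\[
b_j=a_j\varphi(M\eta_j\cdot x),\qquad A_j=b_j(\xi_j^+\otimes\nu_j+\nu_j\otimes\xi_j^-),\qquad\tilde A_j=b_j^2\,\xi_j^+\otimes\xi_j^- .
\]
Then $\|b_j\|_\infty\le C\lambda$. As $M\to\infty$, the proportion of $\Omega$ on which $M\eta_j\cdot x$ lies in the arc tends to $1/(8J)$. Moreover $\varphi^2(M\eta_j\cdot x)-1$ is an $(\eta_j,M)$-wave, and both $\xi_j^+\otimes\xi_j^-$ and its transpose annihilate $\nu_j$. By Lemma \ref{lem:app} we may therefore fix $M$ so that
\begin{equation}\label{slabs}
\Big|\bigcup_j\supp b_j\Big|\le\tfrac14|\Omega|,\qquad\Big\|\D\sum_j\tilde A_j+\D R\Big\|_*\le\varepsilon .
\end{equation}
From now on $K$ denotes constants that may depend on the functions $b_j$ but not on the parameter $\theta$ below.

\textbf{Step II. The ansatz.} Apply Lemma \ref{lem:profiles} with a small $\theta$ and define
\begin{gather*}
P=\sum_jg_jA_j,\qquad Q=\frac12\sum_jg_j^2\tilde A_j,\qquad Z=\D(P+Q),\qquad R'=P(0),\\
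W=\sum_jb_jF_j\,(\xi_j^+,\xi_j^-),\qquad Y=Z-W,\qquad E=(\partial_t-\Delta)(P+Q)+Z^+\otimes Z^- .
\end{gather*}
The equation in \eqref{step-eq} holds by definition, and so do the claims about supports and symmetry. Estimate \eqref{S1} follows from \eqref{slabs} and \eqref{P1}.

\textbf{Step III. Pointwise estimates.} Since $G_j$ is a bounded $(\eta_j,N)$-wave, we have $\|g_j(t)\|_\infty\le Ce^{-N^2t}$ and $\|\nabla g_j(t)\|_\infty\le Ct^{-1/2}e^{-N^2t/2}$. Interpolating and using $N^{-\beta}\le\theta$, we get
\begin{equation}\label{gj}
\|g_j(t)\|_{C^\beta}\le Ct^{-\beta/2}e^{-N^2t/4}\le C\theta t^{-\beta},\qquad\|g_j(t)\|_{C^1}\le C\theta t^{-1/2-\beta}.
\end{equation}
The same bounds hold for $g_j^2$. We have $A_j\nu_j=b_j\xi_j^+$, $A_j^T\nu_j=b_j\xi_j^-$ and $\tilde A_j\nu_j=\tilde A_j^T\nu_j=0$. Apply Lemma \ref{lem:app} to $g_jA_j$ and to $(g_j^2-\langle g_j^2\rangle)\tilde A_j$. The leading terms add up to $W$, so $Y$ consists of the remainders and the terms $\frac12\langle g_j^2\rangle\D\tilde A_j$. By \eqref{gj} and \eqref{P2},
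\[
\|Y(t)\|_\infty\le K\theta t^{-\beta},\qquad\|W(t)\|_\infty\le K\theta\min\{f(t),t^{-1/2-\beta}\}.
\]
By \eqref{square}, the diagonal part $\sum_jF_j^2\tilde A_j$ of $W^+\otimes W^-$ cancels in $E$. What remains is
\begin{align*}
E={}&-\sum_j\Big(2\nabla g_j\cdot\nabla A_j+g_j\Delta A_j+\nabla(g_j^2)\cdot\nabla\tilde A_j+\tfrac12g_j^2\Delta\tilde A_j\Big)\\
&+\sum_{j\ne j'}b_jb_{j'}F_jF_{j'}\,\xi_j^+\otimes\xi_{j'}^-+\{W,Y\}+Y^+\otimes Y^- .
\end{align*}
Using \eqref{gj}, \eqref{P3} and $f(t)\le t^{-1/2}$, we obtain $\|E(t)\|_\infty\le K\theta t^{-1/2-\beta}$ on $(0,T]$.

\textbf{Step IV. Weak norms.} The maximum principle and \eqref{P2} give
$\|e^{s\Delta}F_j(t)\|_\infty\le\|F_j(s)\|_\infty\le\theta f(s)$. Hence, by Lemma \ref{lem:app}, for all $t\geq0$,
\[
\|\D P(t)\|_f\le K\theta,\qquad\|\D P(t)\|_{-1}\le C\lambda+K\theta .
\]
Split $\frac12g_j^2=h+(\frac12\langle g_j^2\rangle-h)+\frac12(g_j^2-\langle g_j^2\rangle)$. Applying \eqref{slabs}, \eqref{P4} and Lemma \ref{lem:app} to the three parts respectively, we find
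\[
\|\D Q(t)+h(t)\D R\|_*\le\varepsilon+K\theta,\qquad t\ge0 .
\]
Now take $K\theta\le\varepsilon$. Since $0\le h\le1$ and $h(0)=1$, the remaining claims follow from \eqref{embed}.
\end{proof}

\subsection{Construction of the principal part}

Let $S=\kappa G_0(x_1)\mathbf m+A_0$, so that
\begin{equation}\label{data}
V(0)+\kappa I(0)=z_0+\D S .
\end{equation}
We cut $S$ into smooth pieces that vanish near the hyperplane $\Sigma=\{x_1=0\}$. For $|x_1|\le\pi$ and $n\geq0$, let $\zeta_{-1}=1$, $\zeta_n=\chi_0(4^{n+1}x_1)$, and
\[
S_n=\kappa\omega_n\psi(4^nx_1)\mathbf m+(\zeta_{n-1}-\zeta_n)A_0,\qquad S_{\le n}=\sum_{m=0}^nS_m .
\]
Then $\|S_n\|_\infty\le C$, $|\supp S_n|\le C4^{-n}$, and $S_{\le n}\to S$ in $L^1$. Furthermore
\begin{equation}\label{Sn}
\|\D S_{\le n}\|_{-1}\le C,\qquad\text{and}\qquad\|\D S_{\le n}\|_f\le C\kappa\quad\text{if }A_0=0 .
\end{equation}
The first bound is Lemma \ref{lem:app} with $N=1$, applied to the partial sums of $G_0$ and to $\zeta_n-\langle\zeta_n\rangle$. The second follows from \eqref{layer-sum} and \eqref{dyadic}.

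Set $R'_{-1}=0$. Suppose that $Z_0,\dots,Z_{n-1}$ and $R'_{n-1}$ have been defined, and that $R'_{n-1}$ vanishes near $\Sigma$. Put
\[
R_n=R'_{n-1}+S_n .
\]
Choose an open set $\Omega_n\supset\supp R_n$ with $\overline{\Omega_n}\cap\Sigma=\emptyset$ and $|\Omega_n|\le|\supp R_n|+4^{-n}$. The number
\[
K_n=1+\sup_{0<t\le T}\|I(t)\|_{L^\infty(\Omega_n)}+\sum_{m<n}\sup_{0\le t\le T}\|Z_m(t)\|_\infty
\]
is finite. Let $\tau_0=T$. For $n\ge1$ choose $\tau_n\in(0,\tau_{n-1}/2)$ such that
\begin{equation}\label{frozen}
\sum_{m<n}\|Z_m(t)-Z_m(0)\|_\infty\le\kappa\qquad\text{for }t\le\tau_n .
\end{equation}
Apply Proposition \ref{prop:step} to $R_n$ and $\Omega_n$ with
\[
\varepsilon_n=\kappa\,2^{-n-1}K_n^{-1}\min\{1,\tau_n\}.
\]
This produces $R_n'$, $Z_n=W_n+Y_n$ and $E_n$, and $R'_n$ again vanishes near $\Sigma$. We write $\rho_n=Z_n(0)-\D(R_n'-R_n)$.

By \eqref{S1}, $\|R_{n+1}\|_\infty\le C(1+\|R_n\|_\infty)^{1/2}+C$ and $|\Omega_{n+1}|\le\frac14|\Omega_n|+C4^{-n}$. Consequently
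\begin{equation}\label{uniform}
\sup_n\big(\|R_n\|_\infty+\|R'_n\|_\infty\big)\le C,\qquad|\Omega_n|\le C2^{-n}.
\end{equation}
The principal part of the solution is
\[
v=V+\kappa I+\sum_{n\ge0}Z_n .
\]
By \eqref{S2}, the series converges uniformly on compact subsets of $\T^d\times(0,T]$.

\subsection{Estimates of the principal part}

From now on $C_*$ denotes constants that depend only on $d$, $\beta$, $T$ and $\sup|V|$.

\begin{proposition}\label{prop:principal}
The field $v$ belongs to $L^2([0,T];L^p)$ for all $p<\infty$ and satisfies
\begin{equation}\label{v-eq}
v(t)=e^{t\Delta}(z_0+\rho)-\int_0^te^{(t-s)\Delta}\D(v^+\otimes v^--\mathcal E)(s)\,ds,
\end{equation}
where
\begin{equation}\label{v-small}
\|\rho\|_*\le\kappa,\qquad\|\mathcal E(t)\|_\infty\le C_*\kappa t^{-1/2-\beta},\qquad\|(v-V)(t)\|_\infty\le C_*\kappa t^{-1/2}.
\end{equation}
Moreover, for $0<t\le T$,
\begin{gather}
\|(v-V)(t)\|_\infty\le C\kappa f(t),\qquad\|(v-\kappa I)(t)\|_\infty=o(f(t))\quad\text{as }t\to0,\label{v-rate}\\
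\|v(t)\|_{-1}\le C,\qquad\text{and}\qquad\|(v-V)(t)\|_f\le C\kappa\quad\text{if }A_0=0 .\label{v-critical}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{S2}, $\|Z_n(t)\|_\infty\le\varepsilon_n(f(t)+t^{-\beta})$, and $\sum\varepsilon_n\le\kappa$. Together with the bounds on $F_0$, this gives the last bound in \eqref{v-small} and the first in \eqref{v-rate}. Each $Z_n$ is bounded and $f(t)\to\infty$, so dominated convergence gives the second claim in \eqref{v-rate}. By \eqref{S1}, \eqref{S2} and \eqref{uniform},
\[
\|Z_n\|_{L^2_tL^p_x}\le C|\Omega_n|^{1/p}+C\varepsilon_n\le C2^{-n/p}.
\]
Thus the partial sums $v_n=V+\kappa I+\sum_{m\le n}Z_m$ converge to $v$ in $L^2_tL^p_x$.

The field $v_n$ satisfies \eqref{v-eq} with $v_n(0)$ in place of $z_0+\rho$ and with the error
\[
\mathcal E_n=\kappa\{V,I\}+\sum_{m=0}^n\big(E_m+\{W_m,v_{m-1}\}+\{Y_m,v_{m-1}\}\big).
\]
On $\Omega_m$, which contains the support of $W_m$, we have $|v_{m-1}|\le\sup|V|+K_m$. Everywhere we have $|v_{m-1}|\le C_*t^{-1/2}$. By \eqref{S2} and the choice of $\varepsilon_m$, the $m$-th summand is at most $C_*\kappa2^{-m}t^{-1/2-\beta}$. Hence $\mathcal E_n$ converges in $L^1_tL^\infty_x$ to a limit $\mathcal E$ that obeys \eqref{v-small}.

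The initial values telescope:
\begin{equation}\label{telescope}
\sum_{m\le n}Z_m(0)=\D(R_n'-S_{\le n})+\sum_{m\le n}\rho_m .
\end{equation}
By \eqref{uniform}, $R_n'\to0$ in $L^1$. In view of \eqref{data}, $v_n(0)\to z_0+\rho$ in distributions, where $\rho=\sum\rho_m$ and $\|\rho\|_*\le\sum\varepsilon_m\le\kappa$. Letting $n\to\infty$ proves \eqref{v-eq}.

Finally, let $\tau_{n+1}\le t\le\tau_n$. For $m>n$ we have $t\ge\tau_m$, so $\|Z_m(t)\|_\infty\le\kappa2^{-m}$. For $m<n$ we use \eqref{frozen} and \eqref{telescope}. The result is
\[
\Big\|\sum_mZ_m(t)-Z_n(t)-\D(R'_{n-1}-S_{\le n-1})\Big\|_*\le3\kappa .
\]
By \eqref{S3}, \eqref{S4}, \eqref{Sn} and \eqref{uniform}, the fields $\D R'_{n-1}$, $\D S_{\le n-1}$, $\D R_n$ and $Z_n(t)$ are bounded by $C$ in $\|\cdot\|_{-1}$. If $A_0=0$, they are bounded by $C\kappa$ in $\|\cdot\|_f$. The same bounds hold for $\kappa I(t)$, and \eqref{v-critical} follows.
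\end{proof}

\section{Construction of the perturbation}\label{sec:perturbation}

By \eqref{v-eq}, the sum $z=v+w$ satisfies \eqref{mild} if
\begin{equation}\label{w-eq}
w(t)=-e^{t\Delta}\rho-\int_0^te^{(t-s)\Delta}\D\big(\mathcal E+\{v,w\}+w^+\otimes w^-\big)(s)\,ds .
\end{equation}

\begin{proposition}\label{prop:w}
There is $\kappa_0>0$, depending only on $d$, $\beta$, $T$ and $\sup|V|$, such that for $\kappa\le\kappa_0$ equation \eqref{w-eq} has a solution with
\[
t^\beta\|w(t)\|_\infty+\|w(t)\|_*\le C_*\kappa,\qquad0<t\le T .
\]
In the hydrodynamic case with $V^+=V^-$ we have $w^+=w^-$.
\end{proposition}

\begin{proof}
For $\mu\geq1$, let $X$ be the Banach space of continuous pairs on $\T^d\times(0,T]$ with finite norm $\|w\|_X=\sup_tt^\beta e^{-\mu t}\|w(t)\|_\infty$. Since $\beta<\frac12$, splitting the integrals at $t/2$ gives
\begin{equation}\label{beta}
t^\beta\int_0^t\frac{s^{-1/2-\beta}}{\sqrt{t-s}}\,ds\le C_*,\qquad t^\beta\int_0^t\frac{e^{-\mu(t-s)}s^{-\beta}}{\sqrt{t-s}}\,ds\le\frac{C_*}{\sqrt\mu}.
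\end{equation}
Write the right-hand side of \eqref{w-eq} as $w_0+\mathcal Lw+\mathcal B(w,w)$, according to the degree in $w$. By \eqref{oseen}, \eqref{v-small} and \eqref{beta},
\[
\|w_0\|_X\le C_*\kappa,\quad\|\mathcal L\|_{X\to X}\le C_*(\mu^{-1/2}+\kappa),\quad\|\mathcal B(w,w')\|_X\le C_*e^{\mu T}\|w\|_X\|w'\|_X .
\]
Fix $\mu$ with $C_*\mu^{-1/2}\le\frac14$. For small $\kappa$ the map is then a contraction of the closed ball of radius $2C_*\kappa$ in $X$. This gives $w$ and its $L^\infty$ bound.

The matrix in \eqref{w-eq} is now bounded by $C_*\kappa s^{-1/2-\beta}$. Hence, for $0<r\le1$,
\[
\|e^{r\Delta}w(t)\|_\infty\le\kappa r^{-\beta}+C_*\kappa\int_0^t\frac{s^{-1/2-\beta}}{\sqrt{t+r-s}}\,ds\le C_*\kappa r^{-\beta}.
\]
In the hydrodynamic case with $V^+=V^-$, we have $v^+=v^-$ and $\rho^+=\rho^-$, and $\mathcal E$ is symmetric. The map then preserves the closed subspace $w^+=w^-$.
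\end{proof}

\section{Proof of main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(a)}, its version in Theorem \ref{thm:2d}\textup{(a)}, and Theorem \ref{thm:target}]
Translate $T_*$ to $0$ and let $V=(U+H,U-H)$. For Theorems \ref{thm:main} and \ref{thm:2d}, take $z_0=V(0)$, so that $A_0=0$, and use the magnetic and the hydrodynamic case respectively. For Theorem \ref{thm:target}, take $z_0=(u_0+B_0,u_0-B_0)$, and use the magnetic case for MHD and the hydrodynamic case for Navier--Stokes.

By Propositions \ref{prop:principal} and \ref{prop:w}, $z=v+w$ belongs to $L^2_tL^p_x$ for all $p<\infty$ and satisfies \eqref{mild}. It is locally bounded, and hence classical, for $t>0$. When $T_*>0$ we extend it by $V$ to earlier times, and the two Duhamel formulas combine into one. This proves items 1 and 4. In the hydrodynamic case with $H\equiv0$ we have $z^+=z^-$, that is, $B\equiv0$.

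The bounds in item 3 and in Theorem \ref{thm:target} follow from \eqref{v-rate}, \eqref{v-critical}, Proposition \ref{prop:w} and \eqref{embed}. A curve that is continuous in distributions and bounded in $W^{-1,\infty}\subset BMO^{-1}$ is weak-* continuous in $BMO^{-1}$.

For item 2, \eqref{v-rate} and $t^{-\beta}=o(f(t))$ give
\begin{equation}\label{expansion}
\|z(t)-\kappa I(t)\|_\infty=o(f(t))\qquad\text{as }t\to0 .
\end{equation}
The claims about $\|u\|_\infty$ and $\|B\|_\infty$ now follow from Lemma \ref{lem:layer}. By \eqref{expansion}, different values of $\kappa$ give different solutions. By \eqref{smoothing}, $\nabla^2z$ and $\nabla^2I$ are $O(f(t)/t)$. Interpolating with \eqref{expansion}, we obtain
\[
\|\nabla z(t)-\kappa\nabla I(t)\|_\infty=o(f(t)/\sqrt t).
\]
The gradient and the curl of $F_0(t,x_1)e_2$ both have size $|\partial_sF_0|$, so Lemma \ref{lem:layer} completes the proof.
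\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(b)} for all $d\geq2$]
This is uniqueness in $L^2_tL^\infty_x$, which is known for the Navier--Stokes equations \cite{CL}. We include the short argument. By Plancherel's theorem, $\int_0^\infty\|e^{t\Delta}\D A\|_2^2\,dt\le\|A\|_2^2$. Let $V$ and $z$ be the Els\"asser pairs of $(U,H)$ and $(u,B)$, and let $\mathcal J$ be an interval at whose left endpoint they agree. Subtracting the two formulas \eqref{mild} and using Minkowski's inequality gives
\[
\|z-V\|_{L^2(\mathcal J;L^2)}\le C\big(\|z\|_{L^2(\mathcal J;L^\infty)}+\|V\|_{L^2(\mathcal J;L^\infty)}\big)\|z-V\|_{L^2(\mathcal J;L^2)}.
\]
If \eqref{diverge} fails, then $z\in L^2_tL^\infty_x$. We can then divide $[T_*,T]$ into finitely many intervals on which the prefactor is less than $1$, and $z=V$ on each of them in turn.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2d}\textup{(b)}]
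As in Zeldovich's anti-dynamo theorem \cite{Z}, we use the maximum principle for the stream function. The main point is that its initial value is attained strongly.

The mean of $B$ is constant, so $B-B_0=\nabla^\perp\phi$ with $\phi$ periodic and $\nabla^\perp=(-\partial_2,\partial_1)$. Let $r=\nabla\times B_0-(u_1B_{0,2}-u_2B_{0,1})$, and normalize $\phi$ by $\langle\phi(t)\rangle=\int_0^t\langle r\rangle$. The induction equation becomes
\[
\partial_t\phi+u\cdot\nabla\phi-\Delta\phi=r,\qquad\|r(t)\|_\infty\le Ct^{-1/2}.
\]
We know that $\nabla\phi\in L^2_{t,x}$ and that $\phi(t)\to0$ in distributions. For $s>0$, the energy identity reads
\[
\|\phi(s)\|_2^2=\|\phi(T)\|_2^2+2\int_s^T\|\nabla\phi\|_2^2-2\int_s^T\!\!\int r\phi\le C+C\sup_{[s,T]}\|\phi\|_2 .
\]
Hence $\phi\in L^\infty_tL^2_x$. The equation then gives
\[
\|\phi(s)\|_{H^{-1}}\le C\int_0^s\big(\|u\|_\infty\|\phi\|_2+\|\nabla\phi\|_2+\|r\|_2\big)\le C\sqrt s .
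\]
Since $\phi\in L^2_tH^1_x$, there are $s_n\to0$ with $\sqrt{s_n}\|\phi(s_n)\|_{H^1}\to0$. By interpolation, $\|\phi(s_n)\|_2\to0$.

On $[s_n,T]$, split $\phi$ into the solution of the homogeneous equation with datum $\phi(s_n)$ and the solution with source $r$ and datum zero. The first tends to $0$ in $L^2$ as $n\to\infty$. The second is bounded by $\int_0^t\|r\|_\infty$, by the maximum principle. Therefore
\[
\|\phi(t)\|_\infty\le\int_0^t\|r\|_\infty\le C\sqrt t .
\]
If $B_0=0$, then $r=0$, and so $B\equiv0$. In general, Duhamel's formula from time $t/2$ shows that $m(\sigma)=\|\nabla\phi(\sigma t)\|_\infty$ satisfies
\[
m(\sigma)\le\frac C{\sqrt{\sigma-1/2}}+C\int_{1/2}^\sigma\frac{m(\sigma')+1}{\sqrt{\sigma-\sigma'}}\,d\sigma',\qquad\tfrac12<\sigma\le1,
\]
with $C$ independent of $t$. The singular Gr\"onwall inequality gives $m(1)\le C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
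The function $f$ is a decreasing rate that satisfies \eqref{diverge}, and $\int_0^1\omega(t)^q\,dt/t<\infty$ for $2<q<\infty$. Thus $f\in L^{2,q}(0,T)$, and the first bound in item 3 gives the Lorentz estimate. An equivalent norm on $B^{-1}_{\infty,q}$ is
\[
\Big(\int_0^1\big(\sqrt s\,\|e^{s\Delta}z\|_\infty\big)^q\,\frac{ds}s\Big)^{1/q}.
\]
By the second bound in item 3, the integrand for $(z-V)(t)$ is at most $(C\kappa\omega(s))^q$. For each fixed $s$ it tends to $0$ as $t\to T_*+$, by continuity in distributions. Dominated convergence gives continuity at $T_*$. The case $q=\infty$ follows by embedding.
\end{proof}

\begin{remark}\label{rem:2.5}
If $d=3$ and $(U,H)$ is independent of $x_3$, then the solutions of Theorem \ref{thm:main}(a) can be taken independent of $x_3$. Let $\mathcal M$ consist of the matrices with symmetric upper left $2\times2$ block and zero $(3,3)$ entry. Use the planar triples of Lemma \ref{lem:geometric}, together with $(e_i\pm e_3,e_i,e_k)$ and $(e_i,e_i\pm e_3,e_k)$ for $\{i,k\}=\{1,2\}$. The matrices $\xi_j^+\otimes\xi_j^-$ span $\mathcal M$, and their sum is a multiple of $\Id_h=e_1\otimes e_1+e_2\otimes e_2$. We have $\D(g\Id_h)=0$ for $g=g(x_1,x_2)$, and the fields $A_j$ take values in $\mathcal M$. With $\mathbf m=2e_3\otimes e_1$, and with all sets and cutoffs chosen independent of $x_3$, the proof is unchanged.
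\end{remark}

We finish by showing that some regularity of $f$ is needed in Theorem \ref{thm:main}.

\begin{proposition}\label{prop:monotone}
There is a nonincreasing function $f(t)\le t^{-1/2}$ on $(0,1]$ that satisfies \eqref{diverge} and has the following property. Every weak solution on $[0,1]$ with $\|z(t)\|_\infty\lesssim f(t)$ belongs to $L^2_tL^\infty_x$.
\end{proposition}

\begin{proof}
Let $t_0=1$ and $t_k=\sigma_k^2t_{k-1}$, where $0<\sigma_k\le2^{-k-1}$ is to be chosen. Set $f=t_k^{-1/2}$ on $(t_{k+1},t_k]$. Then \eqref{diverge} holds. For large $k$, the rescaled solution $z_k(x,t)=\sqrt{t_k}\,z(\sqrt{t_k}x,t_kt)$ is bounded by $k$ for $\sigma_{k+1}^2<t\le2$, and by $k\sigma_k$ for $1<t\le2$.

Estimate \eqref{oseen} and the boundedness of $e^{t\Delta}$ on $L^\infty$ persist for $|\arg t|\le\pi/4$, uniformly in the period. Picard iteration in such sectors extends $z_k$ to a bounded holomorphic $L^\infty$-valued function on a complex neighborhood of $[4^{-k},2]$. The neighborhood and the bound depend only on $k$ and $d$. By the two-constants theorem, $\|z_k(t)\|_\infty\le2^{-k}$ on $[4^{-k},1]$, provided $\sigma_k$ is small enough in terms of $k$ and $d$. With this choice,
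\[
\int_{t_{k+1}}^{t_k}\|z\|_\infty^2\,dt=\int_{\sigma_{k+1}^2}^1\|z_k\|_\infty^2\,dt\le(k^2+1)4^{-k},
\]
which is summable.
\end{proof}

\appendix

\section{Modulated waves}

\begin{lemma}\label{lem:app}
Let $A$ be a smooth matrix field, let $\gamma$ be an $(\eta,N)$-wave, and put $\nu=\eta/|\eta|$. Let $b^+$ and $b^-$ be the orthogonal projections of $A\nu$ and $A^T\nu$ onto $\nu^\perp$. Then $\D(\gamma A)=\partial_\nu\gamma\,(b^+,b^-)+r$, where
\[
\|r\|_\infty\le K\|\gamma\|_{C^\beta},\qquad\|r\|_*\le KN^{-\beta}\|\gamma\|_\infty .
\]
Moreover,
\begin{align*}
\|\D(\gamma A)\|_{-1}&\le\big(C\|A\|_\infty+KN^{-\beta}\big)\|\gamma\|_\infty,\\
\|\D(\gamma A)\|_f&\le K\big(\|\partial_\nu\gamma\|_f+N^{-\beta}\|\gamma\|_\infty\big).
\end{align*}
Here $K$ may depend on $A$ but not on $\gamma$ or $N$, and $C$ depends only on $d$.
\end{lemma}

\begin{proof}
It suffices to treat the first component. Write $A\nu=b+\alpha\nu$ with $b=b^+$. Since $\nabla\gamma=\nu\,\partial_\nu\gamma$ and $b\cdot\nu=0$,
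\begin{align*}
\div(\gamma A)&=b\,\partial_\nu\gamma+\nabla(\alpha\gamma)+\gamma(\div A-\nabla\alpha),\\
\div(b\,\partial_\nu\gamma)&=\partial_\nu(\gamma\div b)-\gamma\,\partial_\nu\div b .
\end{align*}
Therefore
\[
r^+=\mathbb P\big(\gamma(\div A-\nabla\alpha)\big)-\nabla\Delta^{-1}\partial_\nu(\gamma\div b)+\nabla\Delta^{-1}(\gamma\,\partial_\nu\div b).
\]
Each term has the form $\mathcal K(c\gamma)$, where $c$ is smooth and $\mathcal K$ is a Fourier multiplier bounded on $C^\beta$ and on $L^{d/\beta}$. This gives the $L^\infty$ bound.

Write $\gamma=\partial_\nu\Gamma$ with $\|\Gamma\|_\infty\le2\pi N^{-1}\|\gamma\|_\infty$, so that $c\gamma=\partial_\nu(c\Gamma)-\Gamma\partial_\nu c$. The heat estimate from $L^{d/\beta}$ to $L^\infty$ gives, for $s\le1$,
\begin{equation}\label{osc}
\|e^{s\Delta}\mathcal K(c\gamma)\|_\infty\le Ks^{-\beta/2}\min\{1,N^{-1}s^{-1/2}\}\|\gamma\|_\infty\le Ks^{-\beta}N^{-\beta}\|\gamma\|_\infty .
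\end{equation}
This is the bound for $\|r\|_*$. By \eqref{embed}, it remains to estimate $b\,\partial_\nu\gamma$ in the last two norms. For $\|\cdot\|_{-1}$, write $b\,\partial_\nu\gamma=\partial_\nu(b\gamma)-\gamma\,\partial_\nu b$ and apply \eqref{osc} to the second term. For $\|\cdot\|_f$, write
\[
e^{s\Delta}(b\,\partial_\nu\gamma)(x)-b(x)e^{s\Delta}\partial_\nu\gamma(x)=\int_{\mathbb R^d}\Theta_s(x-x')\big(b(x')-b(x)\big)\partial_\nu\gamma(x')\,dx' .
\]
Integrating by parts once or twice bounds the right-hand side by $K\min\{1,N^{-1}s^{-1/2}\}\|\gamma\|_\infty$. For $s\le1$ this is at most $KN^{-\beta}f(s)\|\gamma\|_\infty$.
\end{proof}

\end{document}
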